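# A finite-dimensional proof of the Weinstein conjecture in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Taubes's theorem that every Reeb field on a closed three-manifold has a closed orbit, including his statement about homology classes. The proof uses the three-dimensional Seiberg–Witten equations, but no Floer homology, no four-dimensional analysis and no vortex equations. The solutions come from one min-max value of an explicit real-analytic function on a finite-dimensional vector space.

## 1. Introduction

Let $\lambda$ be a contact form on a closed three-manifold $M$, with Reeb field $v$. Orient $M$ by $\lambda\wedge d\lambda$ and $\xi=\ker\lambda$ by $d\lambda$.

**Theorem** (Taubes [T, Theorem 1]). *Let $e\in H^2(M;\mathbb Z)$ be such that $2e+c_1(\xi)$ is torsion. Then there is a nonempty finite set of closed Reeb orbits $\gamma_i$, with positive integers $m_i$, such that $\sum m_i[\gamma_i]\in H_1(M;\mathbb Z)$ is Poincaré dual to $e$.*

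In the notation of [T], $\xi=K^{-1}$. Classes $e$ as in the theorem exist because $TM$ is trivial.

### Previous proofs

Special cases were proved with holomorphic curves, notably in [Ho] and [ACH]. Hutchings's 2026 survey [H2] describes Taubes's argument as the only known proof of the general case; see [H1] for an exposition. That argument has four parts.

1. Monopole Floer homology and the nonvanishing theorem of Kronheimer and Mrowka [KM] give solutions of the Seiberg–Witten equations with a large parameter $r$.
2. A transversality and bifurcation analysis gives a piecewise smooth min-max value as $r$ varies.
3. A spectral flow estimate bounds the energy of the min-max solutions.
4. Solutions of bounded energy are modelled on planar vortices and concentrate along closed orbits.

Parts 2 and 3 were refined in [CHR], [Su] and [CS], always within Floer homology. Enciso, Peralta-Salas and Torres de Lizaur [EPT] simplified part 4 by replacing vortices with a new maximum principle. They take the existence of the solutions from Taubes.

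### What is new

The main simplification is that parts 1 and 2, including all dependence on [KM], are replaced by finite-dimensional Morse theory (Sections 5 and 6). Three observations make this possible.

- If the connection is truncated first and the spinor afterwards, the three-dimensional Weitzenböck formula alone gives the compactness that Morse theory needs.
- A proper function with small gradient confines the harmonic part of the connection. The topological input is then the Thom isomorphism, whatever the value of $b_1(M)$.
- Łojasiewicz's inequality computes the derivative of the min-max value with no genericity assumption.

In addition, part 4 becomes a short winding number computation (Section 3). The differential identity that bounds the energy above also bounds it below (Section 7). This makes the orbit set nonempty without any study of the trivial solution.

### Credit and prerequisites

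The equations, the estimates in Lemma 1, the heat kernel method of Lemma 3 and the strategy of differentiating a min-max value in $r$ are due to Taubes. We prove everything we need from them. Following the min-max value from the reducible level appears in [CHR] and [Su].

Finite-dimensional approximation in Seiberg–Witten theory is due to Furuta [Fu] and Manolescu [Ma]. It is carried out on the cover of the Picard torus in [KLS], and for contact rational homology spheres in [Ro]. Those constructions rest on four-dimensional compactness theorems. Our min-max is in the spirit of Fadell–Rabinowitz [FR], on an explicit index pair in the spirit of Conley [Co]. The last step uses Struwe's monotonicity trick [St].

We assume the Lichnerowicz formula, standard elliptic and Sobolev theory, the heat parametrix [BGV, Ch. 2], eigenvalue perturbation theory [Ka], Morse theory [Mi], the Thom isomorphism, the Gysin sequence and Łojasiewicz's inequality [Ł].

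## 2. The equations

We may assume that $M$ is connected. Choose a complex structure $J$ on $\xi$ compatible with $d\lambda$, and use the metric $g=\lambda^2+d\lambda(\cdot,J\cdot)$. Writing $\operatorname{curl}=*d$, we have $|\lambda|=1$ and $\operatorname{curl}\lambda=\lambda$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product.

Let $L$ be a Hermitian line bundle with $c_1(L)=e$, and put $S=L\oplus(L\otimes\xi)$. Take a local orthonormal frame $e_1,\ e_2=Je_1,\ e_3=v$ and a local unit section $\ell$ of $L$. Let $\sigma(e_j)$ be the Pauli matrices in the basis $(\ell,\ell\otimes e_1)$. This defines a spin$^c$ structure in which $\sigma(\lambda)=\operatorname{diag}(1,-1)$.

Since $c_1(\det S)=2e+c_1(\xi)$ is torsion, $\det S$ has a flat unitary connection. Let $\nabla^0$ be the corresponding spin$^c$ connection. For a real one-form $a$ put
$$\nabla^a=\nabla^0-ia,\qquad D_a=-i\sum_j\sigma(e_j)\nabla^a_{e_j}=D_0-\sigma(a).$$
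The Lichnerowicz formula reads
$$D_a^2=(\nabla^a)^*\nabla^a+\tfrac14\mathrm{scal}-\sigma(\operatorname{curl}a).\tag{1}$$
For a spinor $\psi$, define the real one-form $q(\psi)=\psi^\dagger\sigma(\cdot)\psi$. Direct computation gives
$$|q(\psi)|=|\psi|^2,\qquad \sigma(q(\psi))\psi=|\psi|^2\psi,\qquad |d^*q(\psi)|\le2|\psi||D_a\psi|.\tag{2}$$

A **solution** with parameter $r\ge1$ is a smooth pair $(a,\psi)$, with $d^*a=0$, such that
$$\operatorname{curl}a=r\lambda-q(\psi)+\varpi,\qquad D_a\psi=0\tag{3}$$
for some harmonic one-form $\varpi$ with $\|\varpi\|\le1$. The energy and the Chern–Simons functional are
$$E(a)=\langle a,\lambda\rangle=\int\lambda\wedge da,\qquad Q(a)=\langle a,\operatorname{curl}a\rangle .$$

Constants denoted by $C$, or implied by $O(\cdot)$, depend only on the geometric data fixed above, unless we say otherwise.

For a solution, write $B=\operatorname{curl}a$ and $\psi=\sqrt r\,\phi$, with $\phi=(\alpha,\beta)$ in the splitting of $S$. Write $\nabla=\nabla^a$, and let $\nabla'$ be its diagonal part. The tensor $\nabla-\nabla'$ does not depend on $a$.

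**Lemma 1.** *There are constants $C_0,C_1>0$ such that every solution has the following properties, where $\mathcal E=E+C_0$.*

*(a) $|\nabla^k\phi|\le C(k)\,r^{k/2}$ and $|\nabla^kB|\le C(k)\,r^{1+k/2}$ for all $k\ge0$.*

*(b) $|\beta|\le Cr^{-1/2}$ and $|\nabla'_v\alpha|\le C$.*

*(c) The function $\mu=r(1-|\phi|^2)+C_1$ is nonnegative, and*
$$\int\mu+\|\nabla'\alpha\|^2+\|B-\mu\lambda\|^2\le C\mathcal E .$$

*(d) $1\le\mathcal E\le Cr$ and $|Q|\le Cr^{2/3}\mathcal E^{4/3}$.*

*Proof.* By (1)–(3),
$$\nabla^*\nabla\phi+r\big(|\phi|^2-\sigma(\lambda)\big)\phi=O(|\phi|).\tag{4}$$
At a maximum of $|\phi|$ this gives $|\phi|^2\le1+C_1/r$. Hence $\mu\ge0$ and $|B|\le Cr$.

In the rescaled metric $rg$, the equations for $(a,\phi)$ have coefficients bounded with all their derivatives, and $\phi$ and $da$ are bounded. Elliptic bootstrapping in a local Coulomb gauge, on balls of fixed radius, gives (a).

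The second component of (4) is
$$\nabla'^*\nabla'\beta+r(1+|\phi|^2)\beta=O(|\nabla\phi|+1).\tag{5}$$
The right side is $O(\sqrt r)$, so the maximum principle gives $|\beta|\le Cr^{-1/2}$. In the metric $rg$, both $\beta$ and its Laplacian are therefore $O(r^{-1/2})$, and hence so is its gradient. In the metric $g$ this says $|\nabla'\beta|\le C$. The first component of $D_a\phi=0$ gives $|\nabla'_v\alpha|\le C(|\nabla'\beta|+1)$. This proves (b).

Since $\lambda$ is orthogonal to the harmonic forms,
$$E=\langle B,\lambda\rangle=r\int(1-|\alpha|^2+|\beta|^2)\ge r\int(1-|\phi|^2).$$
Taking $C_0=C_1\operatorname{Vol}(M)+1$, we get $1+\int\mu\le\mathcal E\le Cr$. Pair (4) with $\phi$ and use $x(1-x)\le1-x$ to obtain
$$\|\nabla\phi\|^2\le r\int|\phi|^2(1-|\phi|^2)+C\le C\mathcal E .$$
Pairing (5) with $\beta$ now gives $r\|\beta\|\le C\mathcal E^{1/2}$. As $B-\mu\lambda=O(r|\beta|+1)$, part (c) follows.

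In particular $\|B\|_{L^1}\le C\mathcal E$. The inverse of curl on coexact forms maps $L^{3/2}$ to $W^{1,3/2}\subset L^3$. Therefore
$$|Q|\le C\|B\|_{L^{3/2}}^2\le C\|B\|_{L^\infty}^{2/3}\|B\|_{L^1}^{4/3},$$
which proves (d). ∎

## 3. From solutions to closed orbits

**Proposition 2.** *There is a constant $E_0>0$ with the following property. If there are solutions $(a_k,\psi_k)$ with $r_k\to\infty$, $E(a_k)>E_0$ and $\sup_kE(a_k)<\infty$, then the conclusion of the Theorem holds.*

*Proof.* In a local unitary trivialization of $L$ we have $\nabla'=d-i(a+a_0)$, where $a_0$ is fixed and $da_0$ is globally defined. Where $\alpha=|\alpha|e^{i\vartheta}$ is nonzero, put
$$\omega=\operatorname{Im}(\nabla'\alpha/\alpha)=d\vartheta-a-a_0 .$$
This form is independent of the trivialization, and $|\omega|\le2|\nabla'\alpha|$ wherever $|\alpha|\ge\frac12$.

If $|\alpha|>\frac12$ on all of $M$, Lemma 1(c) gives
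$$E=-\int d\lambda\wedge\omega-\int\lambda\wedge da_0\le C(E+C_0)^{1/2}.$$
This bounds $E$ by a constant, which we take as $E_0$.

Thus the sets $Z_k=\{|\alpha_k|\le\frac12\}$ are nonempty. Pass to a subsequence along which they converge in the Hausdorff sense to a nonempty compact set $Z$, and the measures $\mu_k\,d\mathrm{vol}$ converge weakly to a finite measure $\mu_\infty$.

*Step 1: orbit segments through $Z$ carry mass.* Fix $\tau>0$ so small that $\tau|\nabla'_v\alpha_k|\le\frac18$, and that every point is the centre of an embedded flow box $\Delta\times[-\tau,\tau]$. Here $\Delta$ is a small transverse disc oriented by $d\lambda$, the coordinates are $(y,z)$, and $v=\partial_z$.

Let $x\in Z$, and choose $x_k\in Z_k$ converging to $x$. By Lemma 1(a), $|\alpha_k|\le\frac58$ on a transverse disc of radius $r_k^{-1/2}/C$ about $x_k$. Flow this disc over a time interval $I\subset[-\tau,\tau]$. The resulting tube has volume at least $|I|/(Cr_k)$. On it $|\alpha_k|\le\frac34$, and so $\mu_k\ge r_k/4$ for large $k$ by Lemma 1(b). In the limit,
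$$\mu_\infty(\text{orbit segment of }x\text{ over }I)\ge c_0|I|,\tag{6}$$
with $c_0>0$ independent of $x\in Z$.

*Step 2: the winding number is positive.* Fix $x\in Z$, and consider the closed box $U=\Delta\times[-\tau/2,\tau/2]$ centred at $x$. By (6), each vertical segment of $U$ that meets $Z$ has mass at least $c_0\tau$. So there are finitely many such segments. Shrink $\Delta$ so that $Z\cap U$ lies on the axis $y=0$.

On any compact subset of $U$ that misses the axis, $|\alpha_k|>\frac12$ for large $k$. Trivialize $L$ over $U$, and let $m_k$ be the winding number of $\alpha_k$ around $\partial\Delta\times\{z\}$. It does not depend on $z$.

Let $\chi(y)\ge0$ be a radial cutoff function, equal to $1$ near $0$ and to $0$ near $\partial\Delta$. For large $k$, Stokes's theorem on each slice gives
$$\int_{\Delta\times\{z\}}\chi\,d(a_k+a_0)=2\pi m_k+\int_{\Delta\times\{z\}}d\chi\wedge\omega_k .$$
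Integrate in $z$. Since $dz(v)=1$, we have $dz\wedge da_k=\big(\mu_k+O(|B_k-\mu_k\lambda|)\big)\,d\mathrm{vol}$. Lemma 1(c) and the Cauchy–Schwarz inequality give
$$\Big|\,2\pi\tau m_k-\int_U\chi\mu_k\,\Big|\le C\,\mathcal E(a_k)^{1/2}\,\|\chi\|_{H^1(\Delta)} .$$
By (6), $\liminf_k\int_U\chi\mu_k\ge c_0\tau$ for every such $\chi$. In two dimensions a logarithmic cutoff makes $\|\chi\|_{H^1}$ as small as we like. Hence $m_k>0$ for large $k$.

*Step 3: conclusion.* It follows that $\alpha_k$ has a zero on every slice of $U$. These zeros can accumulate only on $Z$, so the whole axis of $U$ lies in $Z$. Since $x\in Z$ was arbitrary, $Z$ is invariant under the Reeb flow. By (6) the total length of its orbits is finite. Every orbit has length at least $2\tau$, so $Z$ is a nonempty finite union of closed orbits $\gamma_i$.

Fix a large $k$. The zeros of $\alpha_k$ lie in disjoint tubular neighbourhoods of the $\gamma_i$. After a small perturbation, the zero set is a one-cycle Poincaré dual to $c_1(L)=e$. Its part near $\gamma_i$ is homologous to $\gamma_i$ times the winding number of $\alpha_k$ around a meridian. This number is positive by Step 2. ∎

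The rest of the paper constructs the solutions required by Proposition 2.

## 4. Counting eigenvalues

List the eigenvalues of $D_a$, with multiplicity, as a nondecreasing sequence $\epsilon_j(a)$, $j\in\mathbb Z$. Choose the labelling to be continuous in $a$, with $\epsilon_0(0)<0\le\epsilon_1(0)$. Put
$$\nu(a,\kappa)=\max\{j:\epsilon_j(a)<\kappa\}.$$
This is the net number of eigenvalues that become negative along a path from $D_0$ to $D_a-\kappa$.

**Lemma 3.** *For every solution and every $\kappa$ with $|\kappa|\le K\sqrt r$,*
$$\Big|\nu(a,\kappa)-\frac{Q(a)}{8\pi^2}\Big|\le C(K)\,r^{9/5}.$$

*Proof.* Let $a$ be any one-form whose curl $B$ satisfies the bounds in Lemma 1(a). For $0<t\le1/r$, the heat kernel on the diagonal satisfies
$$e^{-tD_a^2}(x,x)=(4\pi t)^{-3/2}\Big(1-\tfrac t{12}\mathrm{scal}+t\sigma(B)+O(r^2t^2)\Big).\tag{7}$$
This is the standard two-term expansion for the operator (1). To see that the remainder is uniform, pass to the metric $rg$ and the time $t'=rt\le1$. All curvatures and their derivatives are then uniformly bounded. So the two-term parametrix solves the heat equation up to a uniform error $O(t'^{-1/2})$. By Duhamel's formula and the maximum principle, it differs from the true kernel by $O(t'^{1/2})$. Scaling back gives (7).

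Define a smoothed count by
$$\Theta_t(x)=\sqrt{t/\pi}\int_x^\infty e^{-ty^2}dy,\qquad \nu_t(a)=\sum_j\big(\Theta_t(\epsilon_j(a))-1_{j\le0}\big).$$
Since $|\kappa|\sqrt t\le K$, we have $|\Theta_t(x)-1_{x<\kappa}|\le C(K)e^{-tx^2}$. Thus (7) gives
$$|\nu_t(a)-\nu(a,\kappa)|+|\nu_t(0)|\le C(K)\,t^{-3/2}.\tag{8}$$
Note that $\operatorname{tr}\sigma(a)=0$ and $\operatorname{tr}\sigma(a)\sigma(B)=2g(a,B)$. First-order perturbation theory and (7) give, for $0\le u\le 1$,
$$\frac d{du}\nu_t(ua)=\sqrt{t/\pi}\,\operatorname{Tr}\big(\sigma(a)e^{-tD_{ua}^2}\big)=\frac{uQ(a)}{4\pi^2}+O\big(r^2t\|a\|_{L^1}\big).$$
Therefore
$$\nu_t(a)-\nu_t(0)=\frac{Q(a)}{8\pi^2}+O\big(r^2t\|a\|_{L^1}\big).\tag{9}$$

Let $h$ be harmonic with periods in $2\pi\mathbb Z$. Then $D_{a+h}$ is conjugate to $D_a$, so $\epsilon_j(a+h)=\epsilon_{j-k}(a)$ for some integer $k$. By continuity $k$ is independent of $a$. Now $k=\nu_t(h)-\nu_t(0)$, and letting $t\to0$ in (9) shows that $k=0$.

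Adding such an $h$ therefore changes neither $\nu$ nor $Q$. So we may assume that our solution has bounded harmonic part, and then $\|a\|_{L^1}\le Cr$. Take $t=r^{-6/5}$ in (8) and (9). ∎

## 5. A finite-dimensional model

Fix $1\le r_0<r_1$, to be chosen in Section 7. Our parameters are the pairs
$$s=(r,\delta)\in[r_0,r_1]\times[r_1^{-2},r_1^{-1}].$$
Note that $r_1^{-2}\le r\delta\le1$. For a coclosed form $a$ with harmonic part $h$, put $W(a)=\sqrt{1+\|h\|^2}-1$. The gradient and the Hessian of $W$ have norm at most $1$. Define
$$f_s(a,\psi)=r\big(E(a)+\delta W(a)\big)-\tfrac12Q(a)+\langle\psi,D_a\psi\rangle .$$
If $b_1(M)=0$, then $W=0$ and $\delta$ plays no role.

Let $A_N$ be the span of the coclosed eigenforms of curl with eigenvalues in $[-N,N]$, where $N\ge1$. It contains $\lambda$ and the harmonic forms. Let $\Gamma_n$ be the span of the eigenspinors of $D_0$ with eigenvalues in $[-n,n]$. Denote the orthogonal projections onto these spaces by $P$ and $\Pi$.

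From now on we regard $f_s$ as a real-analytic function on the Euclidean space $V=A_N\oplus\Gamma_n$, with the $L^2$ norm. Its gradient is
$$\nabla f_s=\big(r\lambda+r\delta\nabla W-\operatorname{curl}a-Pq(\psi),\ \ 2\Pi D_a\psi\big).\tag{10}$$
Put $s_0=(r_0,r_1^{-2})$, $f_0=f_{s_0}$ and $\Lambda=r_1\|\lambda\|+1$. Then
$$\|\nabla f_s-\nabla f_0\|\le\Lambda,\qquad|f_s(x)-f_0(x)|\le\Lambda\|x\|.\tag{11}$$

Let $V_R\subset V$ be the closed ball of radius $R$. Call a point $x\in V_R$ **slow** if $\|\nabla f_0(x)\|\le4\Lambda$. By (11), every critical point of $f_s$ in $V_R$ is slow.

**Lemma 4.** *There are $N_0$ and $K$, depending on $r_1$ but not on $R$, with the following property. If $N\ge N_0$ and $n\ge n_0(N,R)$, then every slow point satisfies*
$$\|\operatorname{curl}a\|+\|\psi\|+\|\nabla^a\psi\|\le K.$$

*Proof.* At a slow point, $\|\Pi D_a\psi\|\le2\Lambda$ and $\|\operatorname{curl}a+Pq(\psi)\|\le5\Lambda$.

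The $C^1$ norm of $a$ is bounded in terms of $N$ and $R$. Since $D_0\psi=\Pi D_a\psi+\Pi\sigma(a)\psi$, both $\psi$ and $\sigma(a)\psi$ are bounded in $H^1$, independently of $n$. Hence $(1-\Pi)D_a\psi=-(1-\Pi)\sigma(a)\psi$ tends to zero in $L^2$, uniformly, as $n\to\infty$. Choose $n_0$ so that $\|D_a\psi\|\le3\Lambda$.

Now use (1) together with
$$-\langle\operatorname{curl}a,q(\psi)\rangle=-\langle\operatorname{curl}a,Pq(\psi)\rangle\ge\|Pq(\psi)\|^2-5\Lambda\|Pq(\psi)\|.$$
This gives
$$\|\nabla^a\psi\|^2+\tfrac12\|Pq(\psi)\|^2\le22\Lambda^2+C\|\psi\|^2.\tag{12}$$
It therefore suffices to bound $\|\psi\|$.

If no choice of $N_0$ gives a bound, there is a sequence of such points with $N\to\infty$ and $\|\psi\|\to\infty$. Put $\hat q=q(\psi)/\|\psi\|^2$. By (2) and (12), these forms have $L^1$ norm $1$, are bounded in $W^{1,1}$, and satisfy
$$\|d^*\hat q\|_{L^1}\to0,\qquad\|P\hat q\|\to0 .$$
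By Rellich's theorem a subsequence converges in $L^1$. The limit has norm $1$, is coclosed, and is orthogonal to every coclosed eigenform. This contradicts the Hodge decomposition. ∎

Let $A^+\subset A_N$ be the sum of the positive eigenspaces of curl, and put $\rho(r)=\frac12r^2\operatorname{Vol}(M)$. Completing the square gives
$$f_s(a,0)=\rho(r)-\tfrac12Q(a-r\lambda)+r\delta W(a).\tag{13}$$
So $f_s\le\rho(r)$ on $A^+$. Let $\mathbb D\subset A^+$ be a closed ball about $0$, so large that it contains $r_0\lambda$ in its interior and that $f_s<0$ on $\partial\mathbb D$ for all $s$. Its radius can be chosen independently of $N$.

We will do Morse theory on the open set
$$X=\{x\in V:\ f_0(x)<T,\ \ f_0(x)+2\Lambda\|x\|<\Lambda R\}.$$
Put $T_{s_0}=T$, and $T_s=\rho(r_1)+1$ for $s\ne s_0$.

**Lemma 5.** *One can choose $T>\rho(r_1)+1$ and $R$, independently of $N$, so that the following hold for $N\ge N_0$, $n\ge n_0(N,R)$ and all $s$.*

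*(a) $\mathbb D\subset X$, and $\overline X\cap\{f_s\ge0\}\subset V_R$.*

*(b) At each point of $\partial X$ with $0\le f_s<T_s$, both functions defining $X$ have negative derivative along $-\nabla f_s$.*

*Proof.* By Lemma 4, slow points satisfy $|f_s-r\delta W|\le K'$ and $\|x\|\le W+K'$, with $K'$ independent of $N$ and $R$. So on slow points, an upper bound for any one $f_s$ gives upper bounds for $W$, $f_0$ and $\|x\|$ that are independent of $N$ and $R$.

First choose $T$ so that $f_0<T$ at every slow point where some $f_s$ is at most $\rho(r_1)+1$. Then choose $R$ so that $X$ contains $\mathbb D$ and every slow point with $f_0<T$. On $\overline X$, (11) gives $f_s(x)\le\Lambda(R-\|x\|)$. This proves (a).

A point as in (b) lies in $V_R$ but not in $X$, so it is not slow. Thus $\|\nabla f_0\|>4\Lambda$ there. For any vector $u$ with $\|u\|\le2\Lambda$, (11) gives
$$\langle\nabla f_s,\nabla f_0+u\rangle\ge\|\nabla f_0\|^2-3\Lambda\|\nabla f_0\|-2\Lambda^2>0 .$$
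This proves (b). ∎

Fix these $T$ and $R$, and take $n=\max(N,n_0(N,R))$. Let $n_-$ be the number of negative eigenvalues of $D_0$ on $\Gamma_n$, counted over $\mathbb C$. Put $p_N=\dim A^++2n_-$.

**Lemma 6.** *(a) Any sequence of critical points $x_N\in V_R$ of functions $f_{s_N}$, with $N\to\infty$, has a subsequence converging smoothly to a solution. Its parameter $r$ is the limit of the corresponding parameters.*

*(b) For large $N$, every critical point in $V_R$ of every $f_s$ satisfies*
$$\tfrac12\le\mathcal E\le Cr,\qquad|Q|\le Cr^{2/3}\mathcal E^{4/3},\qquad\Big|\,i-p_N-\frac Q{4\pi^2}\Big|\le Cr^{9/5}.\tag{14}$$
*Here $i$ is either the Morse index or the index plus the nullity, and $C$ is independent of $r_0$ and $r_1$.*

*Proof.* (a) Lemma 4 and $\|x_N\|\le R$ bound $a$ in $H^1$. By Kato's inequality they also bound $\psi$ in $L^6$, and hence in $H^1$. The critical point equations are
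$$\operatorname{curl}a=r\lambda+r\delta\nabla W-Pq(\psi),\qquad D_0\psi=\Pi\sigma(a)\psi .$$
The projections are uniformly bounded on each Sobolev space. The multiplication maps $H^1\times H^1\to H^{1/2}$, $H^{3/2}\times H^{3/2}\to H^1$ and $H^k\times H^k\to H^k$ for $k\ge2$ then give bounds in every $H^k$.

A smooth subsequential limit has $D_a\psi=0$, so $q(\psi)$ is coclosed by (2). Hence the limit satisfies (3) with $\varpi=r\delta\nabla W$.

(b) Arguing by contradiction, it suffices to prove (14) for the late terms of a sequence $(a_N,\psi_N)$ that converges to a solution $(a,\psi)$ as in (a). The first two estimates follow from Lemma 1(d).

The Hessian at $(a_N,\psi_N)$ is the quadratic form
$$(b,\eta)\mapsto-Q(b)+2\langle\eta,D_{a_N}\eta\rangle+\Big[r\delta\operatorname{Hess}W(b,b)-4\operatorname{Re}\langle\eta,\sigma(b)\psi_N\rangle\Big].$$
By Lemma 1(a), the bracket has absolute value at most $\kappa(\|b\|^2+2\|\eta\|^2)$ for some $\kappa\le C\sqrt r$. Choose $\kappa$ so that $\pm\kappa$ are not eigenvalues of $D_a$. By Weyl's bound, curl has $O(r^{3/2})$ eigenvalues in $[-\kappa,\kappa]$ on coclosed forms. So
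$$\dim A^++2k_--Cr^{3/2}\ \le\ i\ \le\ \dim A^++2k_++Cr^{3/2},$$
where $k_\pm$ is the number of eigenvalues of $\Pi D_{a_N}|_{\Gamma_n}$ below $\pm\kappa$. (For large $N$, none equals $\pm\kappa$, by the convergence we now describe.)

Consider the paths of operators $D_0-u(\Pi\sigma(a_N)\Pi\pm\kappa)$, $0\le u\le1$. Since $H^1\subset L^2$ is compact, they converge to $D_0-u(\sigma(a)\pm\kappa)$ in the norm of operators $H^1\to L^2$, uniformly in $u$. All these paths start at $D_0$, and the limit paths end at invertible operators. So the spectral flows agree for large $N$. No eigenvalue crosses zero on $\Gamma_n^\perp$ once $n>\kappa$. Hence $k_\pm=n_-+\nu(a,\pm\kappa)$, and Lemma 3 gives the third estimate. ∎

## 6. The min-max value

Fix $N$ large. By (14), $|Q|\le Cr_0^2$ at the critical points of $f_0$ in $V_R$. We can therefore choose an integer $p$ with $p_N\le p\le p_N+Cr_0^2$ such that:

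- **(A)** every critical point of $f_0$ in $V_R$ has index plus nullity at most $p$;
- **(B)** every critical point of $f_s$ in $V_R$ with index at most $p$ has $Q\le C(r_0^2+r^{9/5})$.

**Proposition 7.** *There is a Lipschitz function $c(s)\ge0$ with the following properties.*

*(a) $c(r_0,\delta)=\rho(r_0)$ for all $\delta$.*

*(b) Let $\theta$ be either of the parameters $r$, $\delta$. If $c(s)>0$ and $\partial_\theta c(s)$ exists, then $f_s$ has a critical point $x\in V_R$ of index at most $p$ with*
$$f_s(x)=c(s),\qquad\partial_\theta f_s(x)=\partial_\theta c(s).$$

*Proof.* Homology has $\mathbb Z/2$ coefficients. Write $X_s^t=X\cap\{f_s<t\}$. We use the following form of the basic theorem of Morse theory.

**(M)** *Let $0<t<t'<T_s$ be regular values of $f_s$. Then $H_i(X_s^{t'},X_s^t)=0$, unless some critical point in $X$ with value in $(t,t')$ has* index $\le i\le$ index $+$ nullity.

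Indeed, by Lemma 5 the set $\overline X\cap\{t\le f_s\le t'\}$ is compact and its critical points lie in $X$. Downward gradient lines from $X_s^{t'}$ cannot leave $X$ while $f_s\ge0$. Make $f_s$ Morse on this set by a $C^2$-small change near these critical points. Each new index lies in one of the stated ranges, and the usual attachment of cells proves (M).

The group $G=\mathbb Z/2$ acts on $V$ by $(a,\psi)\mapsto(a,-\psi)$ and preserves $f_s$ and $X$. Let $H^G_*$ denote Borel equivariant homology, and let $w$ generate $H^1(\mathbb{RP}^\infty)$. For any $G$-pair, the Gysin sequence contains the exact piece
$$H_i\longrightarrow H_i^G\xrightarrow{\ \cap w\ }H_{i-1}^G.\tag{15}$$

The action on $\mathbb D$ is trivial. So $H_*^G(\mathbb D,\partial\mathbb D)=H_*((\mathbb D,\partial\mathbb D)\times\mathbb{RP}^\infty)$ has one generator $\zeta_i$ in each degree $i\ge\dim A^+$, and $\zeta_{i+1}\cap w=\zeta_i$. Define
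$$c(s)=\inf\{t>0:\ \zeta_p\text{ maps to zero in }H_p^G(X,X_s^t)\}.$$
If $t>\rho(r)$ then $\mathbb D\subset X_s^t$, so $c(s)\le\rho(r)$. The function $c$ is nondecreasing in $\delta$, because $f_s$ is. It is Lipschitz, because $f_s|_{V_R}$ is Lipschitz in $s$ and $f_s<0$ on $X\setminus V_R$.

*Proof of (a).* By monotonicity it suffices to show $c(s_0)\ge t$ for each regular value $t\in(0,\rho(r_0))$ of $f_0$.

Let $F\subset A_N\oplus0$ be the affine subspace through $r_0\lambda$ parallel to the orthogonal complement of $A^+$ in $A_N$. By (13), $f_0\ge\rho(r_0)$ on $F$. So we have inclusions
$$(\mathbb D,\partial\mathbb D)\subset(X,X_{s_0}^t)\subset(V,V\setminus F).$$
The normal space to $F$ is $A^+\oplus\Gamma_n$. Its equivariant Thom class restricts on $(\mathbb D,\partial\mathbb D)$ to the orientation class times $w^m$, where $w^m$ is the Euler class of $\Gamma_n$ and $m=\dim_{\mathbb R}\Gamma_n$. Hence $\zeta_i$ is nonzero in $H_i^G(X,X_{s_0}^t)$ for all $i\ge\dim A^++m$.

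On the other hand, (A) and (M), with $t'$ increasing to $T$, give $H_i(X,X_{s_0}^t)=0$ for $i>p$. By (15), the map $\cap w$ is injective on $H_i^G(X,X_{s_0}^t)$ for $i>p$. Descending from large $i$, we find that $\zeta_p$ is nonzero in $H_p^G(X,X_{s_0}^t)$. So $c(s_0)\ge t$.

*Proof of (b).* We first claim that whenever $c(s)>0$, there is a critical point in $V_R$ of index at most $p$ at level $c(s)$.

Suppose not. Having index at most $p$ is a closed condition. So there are regular values $0<t<c(s)<t'<T_s$ such that all critical points in $V_R$ with values in $[t,t']$ have index greater than $p$. By (M), $H_i(X_s^{t'},X_s^t)=0$ for $i\le p$. By (15) and induction on $i$, also $H_p^G(X_s^{t'},X_s^t)=0$. Hence
$$H_p^G(X,X_s^t)\to H_p^G(X,X_s^{t'})$$
is injective. This contradicts the definition of $c(s)$ and proves the claim.

Now let $s_k\to s$ be obtained from $s$ by changing $\theta$ by $\varepsilon_k\ne0$. Choose critical points $x_k$ of $f_{s_k}$ as in the claim. A subsequence converges to a critical point $x\in V_R$ of $f_s$, of index at most $p$, at level $c(s)$. Since $f_s$ is affine in $\theta$,
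$$f_{s_k}=f_s+\varepsilon_k\,\partial_\theta f_s,\qquad\nabla f_s(x_k)=-\varepsilon_k\nabla\partial_\theta f_s(x_k).$$

Łojasiewicz's inequality [Ł] states that near a critical point $x$ of a real-analytic function $f$, one has $|f(y)-f(x)|^\gamma\le\mathrm{const}\cdot\|\nabla f(y)\|$ for some $\gamma\in(0,1)$. It gives $f_s(x_k)-f_s(x)=o(\varepsilon_k)$. Therefore
$$c(s_k)-c(s)=\varepsilon_k\,\partial_\theta f_s(x_k)+o(\varepsilon_k),$$
which proves (b). ∎

## 7. Proof of the Theorem

Put $Y(r,\delta)=c(r,\delta)/r+C_0$. By (10), $\langle\psi,D_a\psi\rangle=0$ at critical points. So every critical point at level $c(s)$ satisfies
$$Y=\mathcal E+\delta W-\frac Q{2r}.\tag{16}$$
Fix $\delta$. For almost every $r$ with $c>0$, Proposition 7(b) supplies such a point with index at most $p$ and $\partial_rc=E+\delta W$. Thus
$$\partial_rY=\frac Q{2r^2}.\tag{17}$$
Since $Y$ is Lipschitz, we may integrate this identity.

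**Lower bound.** If $Q<0$, then $\mathcal E\le Y$ by (16). So (14) and (17) give, for either sign of $Q$,
$$\partial_rY\ge-Cr^{-4/3}Y^{4/3},\qquad\text{and hence}\qquad\partial_r\big(Y^{-1/3}\big)\le Cr^{-4/3}.$$
By Proposition 7(a), $Y(r_0,\delta)\ge\frac12r_0\operatorname{Vol}(M)$. As long as $c$ stays positive, we therefore have $Y^{-1/3}\le Cr_0^{-1/3}$. That is, $Y\ge r_0/C$, with $C$ independent of $r_0$ and $r_1$.

Now fix $r_0$ so large that this bound gives
$$Y\ge2(E_0+C_0)+1.\tag{18}$$
This implies $c\ge r$. By continuity $c$ never reaches $0$, so (18) holds for all parameters. From now on $C'$ denotes constants that may depend on $r_0$, but not on $r_1$, $\delta$ or $N$.

**Upper bound.** By (B) and (17), $\partial_rY\le C'r^{-1/5}$, so $Y\le C'r^{4/5}$. Consider any critical point in $V_R$ of index at most $p$ at level $c(s)$. By (B) and (16), it has $\mathcal E\le C'r^{4/5}$. Substituting this into (14) gives
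$$\frac{|Q|}{2r}\le C'r^{-1/15}\,\mathcal E.\tag{19}$$
Choose $r_*\ge r_0$, independent of $r_1$, so that the right side is at most $\mathcal E/2$ for $r\ge r_*$. For such $r$, (16) gives
$$\tfrac23(Y-\delta W)\le\mathcal E\le2Y.\tag{20}$$
Combining (17), (19) and (20), we get $\partial_rY\le C'r^{-16/15}Y$ for $r\ge r_*$. Since $r^{-16/15}$ is integrable at infinity,
$$Y\le C'\quad\text{for all parameters.}\tag{21}$$

**Choice of $\delta$.** Take any $r_1>r_*$ such that $\log r_1$ exceeds the constant in (21). The integral of $d\delta/\delta$ over $[r_1^{-2},r_1^{-1}]$ is $\log r_1$. So there is a $\delta$ at which $\partial_\delta Y(r_1,\delta)$ exists and $\delta\,\partial_\delta Y\le1$.

Apply Proposition 7(b) at $(r_1,\delta)$ with $\theta=\delta$. It gives a critical point with $W=\partial_\delta Y$, and hence with $\delta W\le1$. By (18), (20) and (21), this point satisfies
$$\tfrac43(E_0+C_0)\le\mathcal E\le C'.$$

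Finally let $N\to\infty$, keeping $r_1$ fixed. Lemma 6(a) gives a solution with parameter $r_1$ and $E_0<E\le C'$. This holds for every sufficiently large $r_1$, and $C'$ does not depend on $r_1$. Proposition 2 now proves the Theorem. ∎
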